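\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Nilpotent covers and nugatory crossings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that if a crossing change preserves the oriented isotopy class of a knot in $S^3$, then its crossing circle vanishes in every finite nilpotent quotient of the commutator subgroup of the knot group. No hypothesis is placed on the knot. We deduce the cosmetic crossing conjecture for all positive knots. We also deduce it for a knot whose Alexander polynomial has degree twice the genus, provided that the polynomial is irreducible or that all minimal genus Seifert surfaces are free. The known cases of fibered knots and of knots with L-space branched double covers follow as well. The results hold for generalized crossing changes.
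\end{abstract}

\section{Introduction}

Let $K\subset S^3$ be an oriented knot. A \emph{crossing disk} is an embedded disk $D$ that $K$ meets transversely in two points of opposite sign, and $C=\partial D$ is a \emph{crossing circle}. For $n\neq0$, surgery on $C$ with coefficient $-1/n$ turns $K$ into a knot $K_n\subset S^3$. This is a \emph{generalized crossing change}, and for $n=\pm1$ it is an ordinary one. The change is \emph{nugatory} if $C$ bounds a disk disjoint from $K$. It is \emph{cosmetic} if it is not nugatory but $K_n$ is isotopic to $K$ as an oriented knot. The following is due to X.-S.~Lin \cite[Problem 1.58]{Kirby}.

\begin{conjecture}[Cosmetic crossing conjecture]\label{ccc}
No knot in $S^3$ admits a cosmetic crossing change.
\end{conjecture}

The \emph{generalized} conjecture makes the same assertion for every $n$. Conjecture~\ref{ccc} is known for the unknot \cite{ST}, two-bridge knots \cite{Torisu}, fibered knots \cite{Kal}, special alternating knots \cite{Bon1}, and genus one knots with nontrivial Alexander polynomial \cite{BFKP,Ito1}. Lidman and Moore \cite{LM} proved it when the branched double cover $\Sigma(K)$ is an L-space whose first homology is a sum of cyclic groups of square-free order. Their homological hypothesis serves to show that $C$ lifts to null-homologous curves in $\Sigma(K)$. After partial extensions by Ito \cite{Ito2} and Boninger \cite{Bon2}, Lee \cite{Lee} recently proved that these lifts are null-homologous for every knot. This settles the generalized conjecture whenever $\Sigma(K)$ is an L-space.

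The group $H_1(\Sigma(K))$ is one finite abelian quotient of the commutator subgroup of the knot group. Our main theorem treats all finite nilpotent quotients. Write $\pi=\pi_1(S^3-K)$ and $\pi'=[\pi,\pi]$, and note that $C$ lies in $\pi'$.

\begin{theorem}\label{main}
Let $K$ be any oriented knot in $S^3$, and suppose that a generalized crossing change along $C$ preserves its oriented isotopy class. Then every homomorphism from $\pi'$ to a finite nilpotent group kills $C$. In particular, $C$ lifts to null-homologous curves in every cyclic branched cover of $K$.
\end{theorem}

With nilpotent quotients available, we can prove that crossings are nugatory without an L-space hypothesis. Let $\deg\Delta_K$ be the breadth of the Alexander polynomial, so that $\deg\Delta_K\le 2g(K)$. A Seifert surface is \emph{free} if its exterior is a handlebody.

\begin{theorem}\label{seifert}
Let $K$ be a knot with $\deg\Delta_K=2g(K)$. Suppose that at least one of the following holds:
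\begin{enumerate}
\item[(i)] every minimal genus Seifert surface of $K$ is free;
\item[(ii)] $\Delta_K$ is not a product of two nontrivial Alexander polynomials of knots.
\end{enumerate}
Then $K$ satisfies the generalized cosmetic crossing conjecture.
\end{theorem}

Condition (i) is known for several large families. Recall that a knot is \emph{small} if its exterior contains no closed essential surface.

\begin{corollary}\label{families}
The generalized cosmetic crossing conjecture holds for all positive knots. It also holds for every knot with $\deg\Delta_K=2g(K)$ that is small, Montesinos, algebraically alternating or almost alternating, or whose Alexander polynomial is irreducible.
\end{corollary}

Theorem~\ref{seifert} contains the results of Kalfagianni on fibered knots and of Ito on genus one knots. Theorem~\ref{main}, combined with the last step of the argument in \cite{LM}, recovers the conjecture for L-space branched double covers.

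\begin{remark}
We do not prove Conjecture~\ref{ccc} in full. When $\Delta_K=1$ the group $\pi'$ is perfect, and Theorem~\ref{main} says nothing. Among knots with $\deg\Delta_K=2g(K)$, the case left open is described in Proposition~\ref{structure}.
\end{remark}

The proof of Theorem~\ref{main} stacks infinitely many copies of the cobordism given by the crossing change, and shows that the intersection lattices of its branched covers are diagonal. We then use the absence of zero divisors in a group ring to confine each diagonal basis vector to a single copy. Definite cobordisms and correction terms were applied to the double cover by Lee \cite{Lee}, who also credits the cobordisms to a withdrawn preprint of Caudell. Applying diagonalization to a whole family of finite covers is an idea found in \cite{FHMT}. Our use of Iwasawa algebras is modeled on \cite[\S2]{CFKSV}.

Section~\ref{sec:hom} contains the lattice argument and the key homological result, Theorem~\ref{lifts}. Theorems~\ref{main} and~\ref{seifert} are proved in Section~\ref{sec:proofs}. Section~\ref{sec:ex} proves Corollary~\ref{families} and gives pretzel knots to which none of the earlier results listed above applies.

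\section{Homological obstructions}\label{sec:hom}

Throughout this section $K_n$ is isotopic to $K$ as an oriented knot. Passing to the mirror image if necessary, we assume $n>0$. Let $X$ be the exterior of $K$, with base point on $\partial X$, and let $t\in\pi$ be the meridian. Homology has integer coefficients unless others are shown.

\subsection{Cosmetic crossings and branched covers}

Attach $2$-handles with framing $-1$ to $S^3\times[0,1]$ along $n$ parallel, pairwise unlinked copies $C_1,\dots,C_n$ of $C$. Call the result $W$. The annulus $A=K\times[0,1]\subset W$ runs from $(S^3,K)$ to $(S^3,K_n)$. Identify these two pairs by a diffeomorphism that respects both orientations, the base point and the meridian. This closes $(W,A)$ up to a smooth $4$-manifold $Z$ containing a torus $T$. The handles give a basis of $H_2(Z)$ in which the intersection form is $-I_n$. Since $\lk(K,C)=0$, we have $[T]=0$.

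Seen from either end, $W$ is built from $2$-handles disjoint from $A$. The two ends therefore give surjections $i_0,i_1\colon\pi\to\pi_1(W-A)$. They agree on $t$, and $\ker i_0$ is the normal closure of $C$.

\begin{definition}
A finite quotient $\phi\colon\pi\to G$ is \emph{admissible} if $\phi=\bar\phi\, i_0$ for some homomorphism $\bar\phi$, and $\bar\phi\, i_1=\theta\phi$ for some automorphism $\theta$ of $G$.
\end{definition}

Fix an admissible $G$. Then $\bar\phi$ extends to a surjection
\[
\pi_1(Z-T)\longrightarrow\Gamma_G=G\rtimes_\theta\langle s\rangle ,
\]
where $s$ has infinite order and is the image of the loop traced by the base point. The associated branched cover of $Z$ is a union $\bigcup_{j\in\Z}W_j$ with $W_j=s^jW_0$. Here $W_0$ is the $G$-cover of $W$ branched along $A$. The piece $W_j$ is a cobordism from $Y_j$ to $Y_{j+1}$, where $Y_j=s^jY_0$ and $Y_0=Y_G$ is the $G$-cover of $S^3$ branched along $K$. The handles lift, so $H_2(W_j,Y_j)$ and $H_2(W_j,Y_{j+1})$ are free $\Z G$-modules of rank $n$. Put $W_{[a,b]}=W_a\cup\dots\cup W_b$. If $r$ is a multiple of the order of $\theta$, the quotient of $\bigcup W_j$ by $s^r$ is a closed manifold $Z_r$. It is a regular branched cover of $Z$ of degree $r|G|$.

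\begin{lemma}\label{definite}
The intersection form on $H_2(W_j;\Q)$ is negative semidefinite. Let $Y$ be either $Y_j$ or $Y_{j+1}$. Then the radical of the form is the image of $H_2(Y;\Q)$, and the quotient $V_j$ by the radical maps isomorphically to $H_2(W_j,Y;\Q)$. The map $H_1(Y;\Q)\to H_1(W_j;\Q)$ is an isomorphism.
\end{lemma}

\begin{proof}
The fixed set of a nontrivial deck transformation of $Z_r$ is a union of components of the preimage of $T$. These have self-intersection zero, so the $G$-signature theorem \cite{AS} gives $\sigma(Z_r)=r|G|\,\sigma(Z)$. By Novikov additivity, $\sigma(W_j)=-n|G|$. The image of $H_2(Y;\Q)$ lies in the radical, and the quotient by this image embeds in $H_2(W_j,Y;\Q)$, which has dimension $n|G|$. So the embedding is onto and the quotient is negative definite. The last claim follows from the exact sequence of $(W_j,Y)$.
\end{proof}

Give $V=\bigoplus_jV_j$ the inner product $\ip xy=-x\cdot y$. We call the $V_j$-component of a vector its component at \emph{level} $j$. By Lemma~\ref{definite} and the Mayer--Vietoris sequence, $V$ is the quotient of $H_2(\bigcup W_j;\Q)$ by its radical. Let $L=L_G\subset V$ be the image of integral homology. We regard $H_2(W_j,Y_j)$ and $H_2(W_j,Y_{j+1})$ as lattices in $V_j$.

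Choose a path from the base point to $C$. It determines a lift $\widetilde C$ of $C$ and parallel lifts of the $C_i$. The cores of the handles attached along them give vectors $\kappa_1,\dots,\kappa_n\in V_0$, which form a basis of $V$ as a left $\Q\Gamma_G$-module. Put $\kappa=\sum\kappa_i$, and let $\omega\colon V\to\Q$ be the linear map with $\omega(g\kappa_i)=1$ for all $g\in\Gamma_G$ and all $i$.

\begin{lemma}\label{ends}
Let $0\ne x\in L$ have lowest nonzero level $a$ and highest nonzero level $b$. Then $x$ is represented by a class in $H_2(W_{[a,b]})$. Its component at level $b$ lies in $H_2(W_b,Y_b)$, and its component at level $a$ lies in $H_2(W_a,Y_{a+1})$.
\end{lemma}

\begin{proof}
Represent $x$ in some $W_{[a',b']}$. Its image in the torsion-free group
\[
H_2(W_{[a',b']},W_{[a',b'-1]})=H_2(W_{b'},Y_{b'})
\]
is its component at level $b'$. If this is zero, the class comes from $W_{[a',b'-1]}$. Repeat, and argue in the same way at the other end.
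\end{proof}

Suppose that $G\to\bar G$ is a map of admissible quotients, with kernel $H$. The covering map induces a projection $q$ between the two spaces $V$, with $q(g\kappa_i)=\bar g\kappa_i$. It preserves levels and $\omega$, takes $L_G$ into $L_{\bar G}$, and satisfies
\begin{equation}\label{transfer}
\ip{qx}{qy}=\sum_{h\in H}\ip x{hy}.
\end{equation}
The trivial group is admissible, and for it the vectors $s^j\kappa_i$ are an orthonormal basis of $L$.

\subsection{Diagonalization}

We use two results.
\begin{itemize}
\item (Behrens--Golla \cite[Theorem 4.1]{BG}.) Let $(W',\mathfrak s)$ be a negative semidefinite spin$^c$ cobordism from $(Y,\mathfrak t)$ to itself, with $c_1(\mathfrak t)$ torsion. If the incoming end induces an injection $H_1(Y;\Q)\to H_1(W';\Q)$, then $c_1(\mathfrak s)^2+b_2^-(W')\le0$.
\item (Elkies \cite{Elkies}.) A positive definite unimodular lattice has an orthonormal basis if $|\xi|^2$ is at least its rank for every characteristic vector $\xi$.
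\end{itemize}

\begin{proposition}\label{diagonal}
The set $\cE_G=\{e\in L:|e|=1,\ \omega(e)=1\}$ is an orthonormal basis of both $L$ and $V$. The group $\Gamma_G$ permutes it freely.
\end{proposition}

\begin{proof}
Let $d$ be the order of the torsion subgroup of $H_1(Y_0)$. Below, $r>d^3$ is a multiple of $d!$ and of the order of $\theta$.

\emph{Step 1: the lattice of $Z_r$ is diagonal.} By Lemma~\ref{definite}, all the $H_2(Y_j;\Q)$ have the same image $I$ in $H_2(Z_r;\Q)$. It is isotropic. The subspace $I^\perp$ consists of the classes that meet each $Y_j$ in a rationally null-homologous cycle, so it is the image of $\bigoplus_j H_2(W_j;\Q)$. Hence
\[
I^\perp/I=V^r:=\bigoplus_{j\in\Z/r}V_j .
\]
Let $L^r\subset V^r$ be the image of the integral classes in $I^\perp$. The form on $H_2(Z_r)/\mathrm{torsion}$ is unimodular. It is therefore the orthogonal sum of $-L^r$ and a unimodular lattice $L'$ in which $I\cap L'$ is primitive, isotropic and of half rank. In particular $L^r$ is unimodular.

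The function $x\mapsto x\cdot x \pmod 2$ on $L'$ is linear and vanishes on $I\cap L'$, so $L'$ has a characteristic vector in $I$. Thus every characteristic vector $\xi$ of $L^r$ lifts to a characteristic class of $Z_r$ lying in $I^\perp$. Modulo torsion, this class is dual to $c_1(\mathfrak s)$ for a spin$^c$ structure $\mathfrak s$, and $c_1(\mathfrak s)$ is torsion on $Y_0$. Cut $Z_r$ along $Y_0$ and apply the Behrens--Golla inequality. This gives $|\xi|^2\ge nr|G|=\operatorname{rank}L^r$. By Elkies' theorem, $L^r$ has an orthonormal basis.

\emph{Step 2: signs and freeness.} Let $q\colon Z_r\to Z$ be the covering, $m$ its branching index, and $\widetilde T=q^{-1}(T)$. The Riemann--Hurwitz formula gives
\[
w_2(Z_r)=q^*w_2(Z)+(m-1)\,\mathrm{PD}[\widetilde T].
\]
The class $[\widetilde T]$ is torsion, because $m[\widetilde T]$ is the transfer of $[T]=0$. So the transfer of the characteristic class $\kappa\in H_2(Z)$ is a characteristic vector of $L^r$. Pairing with this vector is $\omega$, and its squared length is $nr|G|$, the rank of $L^r$. Its coordinates in an orthonormal basis are odd, so they are all $\pm1$. Therefore the unit vectors of $L^r$ with $\omega=1$ form an orthonormal basis $\cE^r$, which $G$ permutes. A nontrivial element of $G$ has trace zero on the free $\Q G$-module $V^r$, so it fixes no member of $\cE^r$.

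\emph{Step 3: basis vectors occupy few levels.} Identify each $H_1(Y_j)$ with $H_1(Y_0)$ by $s^j$. Form a directed graph whose vertices are the $d$ torsion elements of this group. It has one edge from $y$ to $y'$ for each $x\in H_2(W_0,\partial W_0)$ whose boundary is $-y$ on $Y_0$ and $y'$ on $Y_1$. Such an $x$ lifts to $H_2(W_0;\Q)$, uniquely up to the radical, and we label the edge by the resulting vector in $V_0$. Edges can be added and subtracted, and their labels add. Since $dx$ lifts to an integral class, a nonzero label has squared length at least $1/d^2$.

By the exact sequence of $(Z_r,\bigcup Y_j)$, the elements of $L^r$ are exactly the label sequences of closed paths of length $r$. Similarly, a finite path from $0$ to $0$ gives an element of $L$.

Represent $e\in\cE^r$ by a closed path. It has at most $d^2$ nonzero labels. Call a maximal run of zero labels a \emph{gap} if its length is at least $d$. There is a gap because $r>d^3$. In any gap some vertex repeats within $d$ steps. As $d!$ divides $r$, that vertex lies on a closed path of length $r$ with all labels zero.

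Suppose there were two gaps. They would split $e$ into nonzero parts $e'$ and $e''$ on disjoint sets of levels. Inserting a zero-labeled closed path of length $r$ into one gap or the other gives two elements $e'+e''$ and $e'+s^re''$ of $L^{2r}$. Their inner product $|e'|^2$ lies strictly between $0$ and $1$, which is impossible in an integral lattice.

So there is exactly one gap, and the nonzero labels lie within $d^3$ consecutive levels. Subtract from the path a zero-labeled closed path of length $r$ that agrees with it at one vertex of the gap. The labels do not change, and the new path passes through $0$ there. Cutting it open shows that $e$ is the image of a vector $\tilde e\in\cE_G$ supported in at most $d^3$ consecutive levels.

\emph{Step 4: conclusion.} The set $\cE_G$ is orthonormal, since it consists of unit vectors in a positive definite integral lattice and contains no opposite pair. Let $x\in V_0$. Translating the lifts $\tilde e$ by powers of $s^r$, we may arrange that $\ip xe=\ip x{\tilde e}$ for all $e\in\cE^r$. Then $|x|^2=\sum\ip x{\tilde e}^2$, so $x$ lies in the span of the $\tilde e$. Thus $\cE_G$ spans $V$, and by integrality it is a basis of $L$. An element of $\Gamma_G$ fixing $e\in\cE_G$ preserves levels, so it lies in $G$. It also fixes the image of $e$ in $V^r$, which belongs to $\cE^r$ for large $r$. By Step 2 it is trivial.
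\end{proof}

By freeness and \eqref{transfer}, each projection $q$ takes $\cE_G$ into $\cE_{\bar G}$. The next lemma reduces the problem to a single vector, whatever the value of $n$.

\begin{lemma}\label{vector}
Given an inverse system of admissible quotients, one can choose $e_1,\dots,e_n\in\cE_G$ for each $G$, compatibly with the projections, so that the following hold for $e=\sum e_i$.
\begin{enumerate}
\item[(a)] The $e_i$ are a $\Z\Gamma_G$-basis of $L$, and $e_i$ projects to $\kappa_i$ for the trivial group.
\item[(b)] $\kappa=ue$ for a unique $u\in\Q\Gamma_G$.
\item[(c)] If $e\in V_0$, then $\widetilde C$ is null-homologous in $Y_G$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $V$ is free of rank $n$, the set $\cE_G$ has $n$ orbits. It projects onto the basis $\{s^j\kappa_i\}$ for the trivial group, so the fiber over $\kappa_i$ is a single $G$-orbit. Any choice of $e_i$ in these fibers satisfies (a). If $n=1$, a compatible choice exists because an inverse limit of nonempty finite sets is nonempty, and (b) is immediate.

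Let $n>1$. For $i\ne j$, the class $\kappa_i-\kappa_j$ is represented by a sphere made of two cores and the annulus between their boundaries. A neighborhood of $C$, together with the handles, lifts homeomorphically. So intersections with this sphere can be computed in $W$:
\begin{equation}\label{roots}
\ip{\kappa_i-\kappa_j}{\kappa_k}=\delta_{ik}-\delta_{jk},\qquad
\ip{\kappa_i-\kappa_j}{g\kappa_k}=0\quad(1\ne g\in\Gamma_G).
\end{equation}
For $i>1$, the vector $\kappa_i-\kappa_1\in L$ thus has squared length $2$. Projecting to the trivial group shows that it equals $e_i-e_1$ for unique elements of $\cE_G$ over $\kappa_i$ and $\kappa_1$. The vector $e_1$ does not depend on $i$, because $\ip{\kappa_i-\kappa_1}{\kappa_j-\kappa_1}=1$ for distinct $i,j>1$. Uniqueness makes these choices compatible. By \eqref{roots}, $\kappa$ is orthogonal to every $g(e_i-e_j)$, which gives (b).

For (c), in either case $ne_i=e+\sum_j(\kappa_i-\kappa_j)$ lies in $V_0$. So the $n|G|$ vectors $ge_i$ with $g\in G$ are an orthonormal basis of $V_0$. By Lemma~\ref{ends} they come from $H_2(W_0)$, so they pair integrally with the relative class $\kappa_1$. Hence $\kappa_1$ is an integer combination of them. It therefore lies in the image of $H_2(W_0)\to H_2(W_0,Y_0)$, and its boundary $[\widetilde C]$ is zero.
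\end{proof}

\subsection{The lift of the crossing circle}\label{tower}

Fix a prime $p$. Let $\Pi$ be the pro-$p$ completion of $\pi'$, and let $\Pi=\Pi_1\supset\Pi_2\supset\cdots$ be its closed lower central series. Since $\Delta_K\not\equiv0\pmod p$, the infinite cyclic cover of $X$ has finite $H_1$ and zero $H_2$ over $\F_p$. So $\Pi$ is topologically finitely generated, and $H^2(\Pi;\F_p)$, which injects into $H^2(\pi';\F_p)$, is zero. Thus $\Pi$ is a free pro-$p$ group \cite[I.4.2]{Serre}, and each $\Pi_k/\Pi_{k+1}$ is a free $\Z_p$-module of finite rank.

Fix $k\geq1$, put $N=\Pi/\Pi_k$, and suppose that $C$ is trivial in $N$. For $i\ge1$, let $P_i$ be the largest quotient of $N$ of exponent dividing $p^i$. It is finite. If conjugation by $t^m$ acts trivially on $P_i$, then
\[
G(i,m)=P_i\rtimes\Z/m
\]
is a quotient of $\pi=\pi'\rtimes\langle t\rangle$.

These quotients are admissible. Indeed, form the analogue of $N$ for $\pi_1(W-A)$. The map $i_0$ identifies it with $N$, because $C$ is trivial in $N$. Then $i_1$ induces a surjective endomorphism $\theta$ of $N$, which is an automorphism because $N$ is a finitely generated profinite group. It commutes with conjugation by $t$, so it induces an automorphism of $G(i,m)$ fixing $t$.

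\begin{theorem}\label{lifts}
If $C$ is trivial in $N$, then $\widetilde C$ is null-homologous in $Y_G$ for every $G=G(i,m)$.
\end{theorem}

\begin{proof}
Choose $e$ and $u$ as in Lemma~\ref{vector} for the whole inverse system. Write $u=\sum_ju_js^j$ with $u_j\in\Q G$; these coefficients are compatible with the projections. Fix one member $G_0=G(i,m)$ of the system, and put $P=P_i$. We will show that $e\in V_0$ for $G_0$.

The inverse limits of the groups $G$ and $\Gamma_G$ are
\[
\widehat G=N\rtimes\widehat\Z,\qquad\widehat\Gamma=\widehat G\rtimes\langle s\rangle .
\]
Let $G_\infty$ be the image of $\pi$ in $\widehat G$. As abstract groups, $\widehat\Gamma$ and its subgroups have finite normal series with torsion-free abelian factors. Their integral group rings are therefore Ore domains \cite[Proposition 2.5]{COT}.

We also need a smaller completion. The automorphism $t^m$ is trivial on the Frattini quotient of $N$, so it has $p$-power order on every $P_{i'}$. The groups $G(i',mp^a)$ thus have inverse limit
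\[
\cG=N\rtimes\varprojlim_a\Z/mp^a .
\]
This is a compact $p$-adic analytic group containing $G_\infty$. Choose an open normal uniform subgroup $\cU$. The completed group ring $\Z_p[[\cU]]$ is a Noetherian domain, and $\Z_p[[N]]$ is a Noetherian local ring \cite[Chapters 7 and 8]{DDMS}. The ring $\Omega=\Z_p[[\cG]]$ is free of finite rank over $\Z_p[[\cU]]$ on each side.

\emph{Step 1: there are an integer $l$ and a nonzero $\delta\in\Z[G_\infty\cap\cU]$ such that $\delta u_j=0$ for all $j\ne l$ and all $G$.}

The module $H_1(X;\Z G_\infty)$ is torsion \cite[Proposition 2.11]{COT}, so some nonzero $\delta_0\in\Z G_\infty$ annihilates the lift of $C$. The left ideal $\Z G_\infty\delta_0$ has the same finite rank as $\Z G_\infty$ over the Ore domain $\Z[G_\infty\cap\cU]$. It therefore contains a nonzero element $\delta$ of this subring.

It follows that the $G_\infty$-cover of $W-A$ contains a compact $2$-cycle $z$ whose image in each $L_G$ is $z_G=\delta\kappa$. Only finitely many translates of $z$ meet $z$, so $|z_G|^2$ is bounded independently of $G$. We have $z_G=w_Ge$ with $w_G=\delta u$. Since $z_G\in L_G$, the coefficients of $w_G$ are integers, and the sum of their squares is $|z_G|^2/n$. So the supports of the $w_G$ have bounded size.

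Choose $G$ for which this size is largest. The support for any finer quotient maps bijectively onto the support for $G$, with the same coefficients. Hence all the $w_G$ are images of a single element $w$ of the ordinary group ring $\Z\widehat\Gamma$. It is nonzero, because $\delta\kappa\neq0$ for some $G$.

Let $*$ be the involution induced by inversion in the group. Orthonormality gives
\[
n\,w_Gw_G^*=\sum_{g\in\Gamma_G}\ip{z_G}{gz_G}\,g .
\]
Since $z_G\in V_0$, only terms with $g\in G$ occur. Hence $ww^*\in\Z\widehat G$. Grade $\Z\widehat\Gamma$ by the exponent of $s$, and let $w_+$ and $w_-$ be the highest and lowest nonzero homogeneous parts of $w$. The highest part of $ww^*$ is $w_+w_-^*$, which is nonzero because there are no zero divisors. Its degree must be zero, so $w$ is homogeneous, say of degree $l$. This proves Step 1.

The element $\delta$ may be a zero divisor in each $\Q G$, so we cannot simply cancel it. We first replace it by a monic polynomial in $t$. From now on $G$ ranges over the groups $G(i',mp^a)$, and we regard each $u_j$ as an element of the ring $\varprojlim\Q_pG$, which contains $\Omega$.

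\emph{Step 2: there is an element $\delta'=t^h+\sum_{c<h}\lambda_ct^c$, with $\lambda_c\in\Z_p[[N]]$ and $c\geq0$, such that $\delta'u_j=0$ for all $j\ne l$.}

Take a Wirtinger presentation of $\pi$ of deficiency one that has $t$ as a generator. Let $B$ be the square matrix obtained from its Fox Jacobian by deleting the column of $t$, and let $\cM$ be the left $\Omega$-module presented by $B$. The Fox derivatives of $C$ define an element $[C]\in\cM$. If $X_G$ is the unbranched $G$-cover of $X$, then $\Z_pG\otimes_\Omega\cM$ is the first homology of $X_G$ with $\Z_p$ coefficients, relative to the preimage of the meridian. The components of that preimage bound disks in $Y_G$. So any element of $\Omega$ that annihilates $[C]$ also annihilates $[\widetilde C]\in H_1(Y_G;\Z_p)$.

Let $\mathfrak m$ be the maximal ideal of $\Z_p[[N]]$. The module $\cM/\mathfrak m\cM$ is presented over $\F_p[[\cG/N]]$ by the abelianization of $B$, whose determinant is $\Delta_K$ up to a unit. It is therefore finite. By the topological Nakayama lemma, $\cM$ is finitely generated over the Noetherian ring $\Z_p[[N]]$. So the submodules generated by $[C],t[C],\dots,t^c[C]$ stabilize. This gives an element $\delta'$ of the stated form with $\delta'[C]=0$.

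Now $\delta'\kappa$ has zero boundary in $H_1(Y_G;\Z_p)$, so it lies in $L_G\otimes\Z_p$ for every $G$. Hence $\delta'u_j\in\Omega$. Right multiplication by $\delta$ is injective on $\Omega$, so $\Omega/\Omega\delta$ has rank zero as a left $\Z_p[[\cU]]$-module. Choose a nonzero $\lambda\in\Z_p[[\cU]]$ with $\lambda\delta'\in\Omega\delta$. For $j\ne l$, Step 1 gives $\lambda(\delta'u_j)=0$. Left multiplication by $\lambda$ is injective on $\Omega$, so $\delta'u_j=0$.

\emph{Step 3: $e$ lies at level zero.}

Put $G_a=P\rtimes\Z/mp^a$ and $\tau=t^m$, which is central in each $G_a$. The image of $\delta'$ in the skew polynomial ring $\Q_p[P][t]$ is monic, so it generates a left ideal of finite codimension. This ideal contains $\psi(\tau)$ for some nonzero polynomial $\psi$ over $\Q_p$. Thus $\psi(\tau)u_j=0$ in $\Q_pG_a$ for all $a$ and all $j\ne l$. The element $\tau$ has $p$-power order in $G_a$, and $\psi$ has finitely many roots. So there is an integer $b$, independent of $a$, such that $\nu=\tau^{p^b}-1$ annihilates all these $u_j$.

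Let $a\ge b$, and write $x_a=s^le\in L_{G_a}$. Then $\nu\kappa=u_l\nu x_a$, so
\[
\Q G_a\,\nu\kappa\subset\Q G_a\,\nu x_a .
\]
The left side has the dimension of $\Q G_a\nu$, and the right side has at most that dimension. They are therefore equal, and $\nu x_a\in V_0$. In other words, the components of $x_a$ at nonzero levels are invariant under
\[
H=\langle\tau^{p^b}\rangle=\ker(G_a\to G_b),\qquad|H|=p^{a-b}.
\]
The projection $q$ is injective on $H$-invariant vectors. So, apart from level zero, $x_a$ and $x_b=q(x_a)$ are nonzero at the same levels.

Suppose that the highest nonzero level $j$ of $x_b$ is positive. By Lemma~\ref{ends}, the component of $x_a$ at level $j$ is an $H$-invariant element of the free $\Z G_a$-module $H_2(W_j,Y_j)$. Its projection is therefore divisible by $p^{a-b}$ in the corresponding lattice for $G_b$. This projection is a nonzero vector independent of $a$, which is absurd for large $a$. The same argument with $H_2(W_j,Y_{j+1})$ shows that the lowest nonzero level is not negative. Hence $x_b\in V_0$.

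Projecting to the trivial group gives $s^l\kappa\in V_0$, so $l=0$. Projecting to $G_0$ gives $e\in V_0$, and Lemma~\ref{vector}(c) completes the proof.
\end{proof}

\begin{remark}
Step 1 needs $w$ to be a single element of the group ring and not a matrix. This is where we use that there is only one crossing circle, and the restriction is necessary. The figure-eight knot can be unknotted and then recovered by two crossing changes of the same sign, and the first crossing circle lifts to a generator of $H_1(\Sigma(4_1))\cong\Z/5$.
\end{remark}

\section{Proofs of main theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
Fix a prime $p$. We show by induction that $C$ is trivial in $\Pi/\Pi_k$. This is clear for $k=1$. Assume it for $k$, and use the notation of Section~\ref{tower}.

Let $P'$ be the largest quotient of $\Pi/\Pi_{k+1}$ of exponent dividing $p^i$. The kernel $Q$ of $P'\to P_i$ is the image of $\Pi_k$, so it is abelian. Choose $m$ so that $t^m$ acts trivially on $P'$, and put $G=G(i,m)$. The map $\pi\to P'\rtimes\Z/m$ kills $t^m$. It therefore induces a homomorphism
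\[
\pi_1(Y_G)=\ker\bigl(\pi/\langle\!\langle t^m\rangle\!\rangle\to G\bigr)\longrightarrow Q ,
\]
which factors through $H_1(Y_G)$. By Theorem~\ref{lifts}, it kills $\widetilde C$. So $C$ is trivial in $P'$ for every $i$, and hence in $\Pi/\Pi_{k+1}$.

Thus $C$ is trivial in $\Pi$ for every $p$. A finite nilpotent group is a product of $p$-groups, so the first assertion follows. The first homology of a cyclic branched cover is a finitely generated abelian quotient of $\pi'$. Such a group is residually finite, which gives the second assertion.
\end{proof}

\begin{remark}
In $\Sigma(K)$ the crossing disk lifts to an annulus, so each lift of $C$ is isotopic to the lift of the crossing arc. By Theorem~\ref{main} this knot is null-homologous. When $\Sigma(K)$ is an L-space, Lidman and Moore \cite{LM} show that the crossing is then nugatory, using Gainullin's surgery characterization of the unknot \cite{Gai}. This recovers the L-space case of Conjecture~\ref{ccc}, first proved by Lee \cite{Lee}.
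\end{remark}

\subsection{Proof of Theorem \ref{seifert}}

Theorem~\ref{seifert} follows at once from the next statement. The reduction to an arc on a minimal genus Seifert surface is standard; see \cite{ST} and \cite[\S2]{BFKP}.

\begin{proposition}\label{structure}
Suppose that $\deg\Delta_K=2g(K)$ and that $K$ admits a cosmetic generalized crossing change. Then $K$ has a minimal genus Seifert surface $S$, with exterior $M$, such that:
\begin{enumerate}
\item[(a)] $\pi_1(M)$ is not residually a finite $p$-group for any prime $p$ not dividing the leading coefficient of $\Delta_K$. In particular, $S$ is not free.
\item[(b)] The crossing arc separates $S$ into two surfaces $S_1$ and $S_2$ of positive genus, and the Seifert form of $S$ is the block sum of those of $S_1$ and $S_2$. In particular, $\Delta_K=\Delta_{\partial S_1}\Delta_{\partial S_2}$, and neither factor is trivial.
\end{enumerate}
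\end{proposition}

\begin{proof}
Since $C$ is unknotted and the change is not nugatory, the exterior of $K\cup C$ is irreducible. Let $S$ have least genus among Seifert surfaces of $K$ disjoint from $C$. By Gabai \cite[Corollary 2.4]{Gabai}, $S$ remains norm minimizing after all but at most one Dehn filling along $C$. So its genus is $g(K)$ or $g(K_n)$, and these are equal.

The intersection $D\cap S$ consists of an arc $\gamma$ joining the two points of $D\cap K$, and possibly some circles. Shrinking $D$ to a neighborhood of $\gamma$ changes $C$ only by an isotopy in $S^3-K$. We may thus take $C$ to be the curve on $\partial M$ that runs along the two push-offs of $\gamma$.

Let $i_\pm\colon H_1(S)\to H_1(M)$ be the push-off maps. They are given by a Seifert matrix $\Theta$ and its transpose. Because $\deg\Delta_K=2g(K)$, the number $\det\Theta$ is, up to sign, the leading coefficient of $\Delta_K$. Let $p$ be a prime not dividing it. Then both push-offs are $\F_p$-homology equivalences. By Mayer--Vietoris, so is the inclusion of $M$ into the infinite cyclic cover of $X$. Stallings' theorem \cite{Stallings} states that a homomorphism inducing an isomorphism on $H_1(\,\cdot\,;\F_p)$ and a surjection on $H_2(\,\cdot\,;\F_p)$ induces isomorphisms on all mod $p$ lower central quotients. So $\Pi$ is also the pro-$p$ completion of $\pi_1(M)$. By Theorem~\ref{main}, $C$ is trivial in this completion.

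If $\pi_1(M)$ were residually a finite $p$-group, then $C$ would be null-homotopic in $M$. By Dehn's lemma it would bound a disk in $M$, and the change would be nugatory. Free groups are residually finite $p$-groups, so (a) follows.

For (b), note first that $C$ is zero in $H_1(M;\F_p)$. If $\gamma$ were non-separating, some curve on $S$ would cross it once, and so link $C$ once. Hence $\gamma$ separates $S$ into $S_1$ and $S_2$. Neither is a disk, since otherwise $C$ would bound a disk in $\partial M$.

Let $x_1,y_1,\dots,x_h,y_h$ be a symplectic basis of $H_1(S_1)$. The curve $C$ bounds the subsurface of $\partial M$ formed from the two oppositely oriented push-offs of $S_1$. Up to sign, its class in $\Pi_2/\Pi_3=\Lambda^2H_1(M;\Z_p)$ is therefore
\[
\sum_j i_+x_j\wedge i_+y_j-\sum_j i_-x_j\wedge i_-y_j .
\]
This class is zero, so the two sums are equal. The maps $i_\pm$ are injective. So the smallest subspace $E\subset H_1(M;\Q_p)$ whose exterior square contains this common bivector is
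\[
E=i_+H_1(S_1;\Q_p)=i_-H_1(S_1;\Q_p).
\]
The map $i_+-i_-$ is injective, since $\Theta-\Theta^T$ is unimodular. It therefore takes $H_1(S_1;\Q_p)$ onto $E$. For $x\in H_1(S_1)$ and $y\in H_1(S_2)$ we have
\[
\lk(i_+x-i_-x,\,y)=\pm\,x\cdot y=0 .
\]
Thus all of $E$ has zero linking number with $H_1(S_2)$, and in particular $\lk(i_\pm x,y)=0$. So $\Theta$ is a block sum $\Theta_1\oplus\Theta_2$. Each $\det\Theta_j$ is nonzero, so $\deg\Delta_{\partial S_j}=2g(S_j)>0$.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Knots with free Seifert surfaces}

\begin{proof}[Proof of Corollary \ref{families}]
A positive knot satisfies $\deg\Delta_K=2g(K)$ by Cromwell \cite{Cromwell}. Ozawa \cite{Oz1} proved that all its incompressible Seifert surfaces are free. So Theorem~\ref{seifert}(i) applies.

Suppose next that a minimal genus Seifert surface $S$ is not free. Its exterior is irreducible and not a handlebody, so it contains a closed incompressible surface $F$ of positive genus. As $S$ is incompressible, $F$ is incompressible in $X$. Every curve on $F$ misses $S$, and so has linking number zero with $K$. Thus $F$ is neither boundary parallel nor meridionally compressible. Small knots have no such surface by definition. Neither do almost alternating knots \cite{Adams} or algebraically alternating knots \cite{Oz2}, and the latter include all Montesinos knots. So Theorem~\ref{seifert}(i) applies to these knots when $\deg\Delta_K=2g(K)$. An irreducible Alexander polynomial satisfies condition (ii).
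\end{proof}

\subsection{Further examples}

\begin{example}[Pretzel knots]
Let $K=P(c_1,\dots,c_{2g+1})$ with every $c_j$ odd. Put $a_j=(c_j+1)/2$ and $b_j=(c_j-1)/2$. The standard genus $g$ surface has a tridiagonal Seifert matrix $\Theta$. Its $j$th diagonal entry is $a_j+b_{j+1}$, and its entries in positions $(j,j+1)$ and $(j+1,j)$ have product $a_{j+1}b_{j+1}$. Expanding, and using $a_j-b_j=1$, we find
\[
\det\Theta=\sum_j a_1\cdots a_{j-1}\,b_{j+1}\cdots b_{2g+1}=\prod_ja_j-\prod_jb_j .
\]
If this is nonzero, then $\deg\Delta_K=2g=2g(K)$. By Corollary~\ref{families}, the generalized cosmetic crossing conjecture holds for $K$ whenever $\prod(c_j+1)\ne\prod(c_j-1)$.

For instance, take $K=P(c,c,c,-c,-c)$ with $c\ge3$ odd. Then $\det\Theta=(c^2-1)^2/16>1$, so $K$ has genus two and is not fibered. Up to orientation, $\Sigma(K)$ is the Seifert fibered space over $S^2$ with normalized invariants
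\[
\bigl(-2;\ \tfrac1c,\ \tfrac1c,\ \tfrac1c,\ 1-\tfrac1c,\ 1-\tfrac1c\bigr).
\]
It carries a horizontal foliation \cite{EHN}, so it is not an L-space \cite{LS}. In particular, $K$ is neither alternating nor two-bridge. These knots therefore lie outside all the previously known classes listed in the introduction.
\end{example}

\end{document}
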